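\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\Om}{\Omega}
\newcommand{\dOm}{{\partial\Omega}}
\newcommand{\hj}{\hat\jmath}
\newcommand{\hh}{\mathsf h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
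\newcommand{\step}[2]{\par\medskip\noindent{\bf Step #1}. {\it #2}}

\title{Global Jacobian and vortex exit in the mean-field limit of the
time-dependent Ginzburg-Landau equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Chapman-Rubinstein-Schatzman equation describes the density of vortices in a
bounded superconductor. We derive it from the time-dependent Ginzburg-Landau
equations with their natural boundary conditions, for all times and with vortices
leaving the sample. The number of vortices satisfies
$1\ll N\ll|\log\eps|/(\log|\log\eps|)^2$, and the initial density is any
nonnegative measure. The main step is a sharp estimate at the boundary: a change
of the degree by one costs, at leading order, a dissipation of at least
$\pi|\log\eps|$ inside a thin boundary layer. The global Jacobian transfers this
estimate to the interior and gives the boundary condition of the limit. We also
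prove a weak-strong uniqueness theorem, which identifies the limit when the
initial density is bounded and not smaller than the applied field.

\medskip
\noindent{\it AMS classification:} Primary: 35Q56, Secondary: 35B25, 82D55

\noindent{\it Keywords:} Ginzburg-Landau vortices, global Jacobian, mean-field
limit, vortex exit, weak-strong uniqueness
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Om\subset\R^2$ be a smooth, bounded, simply connected domain with outer
normal $\nu$ and tangent $\tau=\nu^\perp=(-\nu_2,\nu_1)$. Given a small $\eps>0$
and a constant applied field $h_{ex}$, the Ginzburg-Landau energy of
$u:\Om\to\mathbb C$ and $A:\Om\to\R^2$ is
\[
E=\int_\Om e\,dx,\qquad e=\frac12|\nabla_Au|^2+W+\frac12(h-h_{ex})^2,\qquad
W=\frac{\rho^2}{4\eps^2},\qquad \rho=1-|u|^2.
\]
Here $\nabla_A=\nabla-iA$ and $h=\curl A$. The current is
$j=\langle iu,\nabla_Au\rangle$ and the vorticity is $\mu=\curl j+h$. We study the
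gradient flow of $E$, with time variable $s$ and electric potential $\Phi$:
\begin{equation}\label{gl}
\begin{cases}
f:=\partial_su-i\Phi u=\nabla_A\cdot\nabla_Au+\eps^{-2}\rho u&\text{in }\Om,\\
\cE:=\nabla\Phi-\partial_sA=-\nabla^\perp h-j&\text{in }\Om,\\
\nu\cdot\nabla_Au=0,\quad h=h_{ex}&\text{on }\dOm.
\end{cases}
\end{equation}
The initial data lie in $H^1$ and satisfy $|u|\le1$. The solution is then global,
unique up to gauge and smooth for $s>0$, and $|u|\le1$ persists \cite{CHL,Du}.
With $L=|\log\eps|$ and a fixed $C_0$, we work in the regime
\begin{equation}\label{regime}
E|_{s=0}\le C_0NL,\qquad |h_{ex}|\le C_0N,\qquad 1\le N\ll\frac{L}{(\log L)^2}.
\end{equation}
The parameter $N=N(\eps)$ measures the number of vortices. When $N\to\infty$ and
$h_{ex}/N\to\lambda$, Chapman-Rubinstein-Schatzman \cite{CRS} and E \cite{E}
predicted that, in the time $t=2Ns/L$, the density $\omega=\lim\mu/N$ solves
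\begin{equation}\label{crs}
\partial_t\omega=\dv(\omega\nabla\hh),\qquad -\Delta\hh+\hh=\omega\ \text{ in }\Om,
\qquad \hh=\lambda\ \text{ on }\dOm,
\end{equation}
provided it is nonnegative. Our aim is to prove this when vortices leave $\Om$.

\medskip
\noindent{\bf Finitely many vortices}. For bounded $N$ the motion law is due to Lin
\cite{Lin} and Jerrard-Soner \cite{JS98}, and with magnetic field to Spirn
\cite{Sp} and Sandier-Serfaty \cite{SS04}. Without magnetic field, collisions were
analysed by Bethuel-Orlandi-Smets \cite{BOS1,BOS2} in the plane and by Serfaty
\cite{Se07} in bounded domains. These works assume an energy of order $L$.

\medskip
\noindent{\bf Mean-field limits without exit}. Kurzke-Spirn \cite{KS} obtained the
first mean-field limit, for $N\ll(\log\log L)^{1/4}$, by following vortices that
stay away from each other and from the boundary. Serfaty \cite{Se17} reached
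$1\ll N\lesssim L$ in the whole plane with a modulated energy, and
Duerinckx-Serfaty \cite{DS} added pinning and forcing. Bounded domains are left
open in \cite[Section 1.3.3]{Se17}, for lack of a control of the change of energy
when vortices enter or exit. The limit equation was studied by Lin-Zhang
\cite{LZ} and, in bounded domains, by Ambrosio-Serfaty \cite{AS} and Mainini
\cite{Ma}.

The difficulty is one of scales. Equation \eqref{crs} is driven by an interaction
energy of order $N^2$, whereas the vortices that leave release an energy of order
$NL\gg N^2$. The energy balance alone would allow this energy to come back into
$\Om$, for instance as antivortices.

\medskip
\noindent{\bf Notation}. We set $d(x)=\dist(x,\dOm)$ and $\varphi_r=\min(1,d/r)$.
Balls are intersected with $\Om$, and $E(U,s)$ or $E(U)$ is the energy in $U$ at
time $s$. The dissipation is $D=|f|^2+|\cE|^2$, and $F^2=\int_\Om D\,dx$. Constants
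do not depend on $\eps$, which is always assumed small. We write $\hh[\omega]$ for
the solution of the elliptic problem in \eqref{crs}. The Dirichlet Green functions
(and operators) of $-\Delta$ and $-\Delta+1$ are $G$ and $\Gamma$.

\subsection{Global Jacobian}

Ignat-Kurzke \cite{IK} detect singularities at the boundary by pairing the current
with $\nabla^\perp\varphi$ for functions $\varphi$ that need not vanish on $\dOm$.
They show that this \emph{global Jacobian} hardly changes when $u$ is replaced by a
nearby map of unit length. We adapt their idea to maps with interior vortices. The
map $u/\max(|u|,\frac12)$ has unit length outside $Z=\{|u|\le\frac12\}$. Its
current and vorticity are
\[
\hj=\frac{j}{\max(|u|,\frac12)^2},\qquad \hat\mu=\curl\hj+h,
\]
and $\hat\mu=0$ outside $Z$. The difference $q=\hj-j$ satisfies
\begin{equation}\label{stab}
|q|\le\rho|\hj|\le2\rho|\nabla_Au|,\qquad\text{hence}\qquad \|q\|_{L^1}\le C\eps E.
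\end{equation}
So the two global Jacobians differ by at most $C\eps E\|\nabla\varphi\|_\infty$.
The new one has an interior part and a boundary part:
\begin{equation}\label{gj}
-\int_\Om\hj\cdot\nabla^\perp\varphi
=\int_\Om\varphi\,(\hat\mu-h)-\int_\dOm\varphi\,\hj\cdot\tau .
\end{equation}
If $Z\cap\dOm=\emptyset$, the choice $\varphi=1$ gives
$\int_\Om\hat\mu=2\pi\deg(u,\dOm)$. Harmonic functions $\varphi$ will identify the
limit of the boundary current.

\subsection{Main results}

Our first theorem shows that the energy of a vortex that leaves is dissipated next
to the boundary. It requires no preparation of the data and no sign condition.

\begin{thm}\label{thm:exit}
Assume \eqref{regime} and fix $\delta\in(0,\frac1{100}]$. For small $\eps$ there is
a set $\cT\subset[0,\infty)$ with $|\cT|\le\eps^\delta$ such that the following
holds.
\begin{itemize}
\item[i)] {\bf Vortex-free layer}. If $s\notin\cT$, then $|u(s)|>\frac12$ on
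$\{d\le\eps^{2\delta}/2\}$.
\item[ii)] {\bf Cost of an exit}. If $s<s'$ lie outside $\cT$, then
\[
\pi L\,\big|\deg(u(s'),\dOm)-\deg(u(s),\dOm)\big|
\le(1+8\delta)\int_s^{s'}\!\!\int_{\{d<\eps^\delta\}}D .
\]
\end{itemize}
\end{thm}

To state the mean-field limit we symmetrise the nonlinearity, following Delort
\cite{De} and Schochet \cite{Sc}. For a measure $\omega$ on $\overline\Om$ without
atoms, put
\[
\cQ(\omega;\chi)=-\frac12\iint\big(\nabla\chi(x)\cdot\nabla_x\Gamma
+\nabla\chi(y)\cdot\nabla_y\Gamma\big)\,d\omega(x)\,d\omega(y)
-\int\nabla\hh[0]\cdot\nabla\chi\,d\omega .
\]
For bounded densities this is $-\int\nabla\hh[\omega]\cdot\nabla\chi\,d\omega$. By
\eqref{disc} below, the kernel of the first term (with its factor $-\frac12$) is
bounded if $\partial_\nu\chi=0$ and bounded above if $\partial_\nu\chi\le0$.

\begin{df}\label{def:weak}
A {\bf weak solution with absorption} of \eqref{crs} consists of measures
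$\omega_t\ge0$ on $\overline\Om$, without atoms for a.e.\ $t$, and an exit measure
$\sigma\ge0$ on $[0,\infty)\times\dOm$. We require that
$m_t=\omega_t+\sigma([0,t]\times\cdot)$ is weakly continuous, that $m_0$ is the
initial datum, and that for $t'<t$
\begin{equation}\label{weak}
\int\chi\,d(m_t-m_{t'})\le\int_{t'}^t\cQ(\omega_r;\chi)\,dr\qquad
\text{for all }\chi\in C^\infty(\overline\Om)\text{ with }\partial_\nu\chi\le0 .
\end{equation}
\end{df}

Equality holds if $\partial_\nu\chi=0$, so \eqref{crs} is satisfied in $\Om$. The
sign of $\sigma$ means that no vortices enter.

\begin{thm}\label{thm:limit}
Assume \eqref{regime}, $N\to\infty$ and $h_{ex}/N\to\lambda\in\R$. Let
$\omega^0\ge0$ be a finite measure on $\Om$, and suppose that at $s=0$
\[
\frac\mu N\to\omega^0\ \text{ in }\mathcal D'(\Om),\qquad
\frac{2E}{NL}\to\omega^0(\Om).
\]
Set $t=2Ns/L$. Then every sequence $\eps\to0$ has a subsequence for which there is a
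weak solution with absorption $(\omega,\sigma)$, starting from $\omega^0$, with the
following properties.
\begin{itemize}
\item[i)] {\bf Vorticity and field}. For every $t\ge0$, $\mu/N\to\omega_t$ in
$\mathcal D'(\Om)$. Moreover, $h/N\to\hh[\omega_t]$ in
$L^2_{loc}([0,\infty);W^{1,3/2}(\Om))$.
\item[ii)] {\bf Dissipation}. $N^{-2}D\,dx\,dt\wto\sigma$ as measures on
$[0,\infty)\times\overline\Om$.
\end{itemize}
\end{thm}

The data may have an excess energy $o(NL)$, where \cite{Se17} asks for $o(N^2)$.

We call a bounded density $\bar\omega_t$ an {\bf outflow solution} if the
log-Lipschitz field $\bar V=-\nabla\hh[\bar\omega_t]$ satisfies
$\bar V\cdot\nu\ge0$ and $\bar\omega_t$ is the image of $\bar\omega_0$ under its
flow, trajectories being removed when they reach $\dOm$.

\begin{thm}\label{thm:unique}
Let $0\le\omega^0\in L^\infty(\Om)$ and $T>0$.
\begin{itemize}
\item[i)] {\bf Existence}. If $\omega^0\ge\lambda$, there is an outflow solution
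$\bar\omega$ on $[0,T]$ starting from $\omega^0$.
\item[ii)] {\bf Weak-strong uniqueness}. Whenever such a solution exists, every weak
solution with absorption starting from $\omega^0$ satisfies $\omega_t=\bar\omega_t$
on $[0,T]$.
\end{itemize}
\end{thm}

\begin{cor}
If $\omega^0\in L^\infty(\Om)$ and $\omega^0\ge\lambda$ in Theorem \ref{thm:limit},
then the whole family $\mu/N$ converges, for every $t\ge0$, to the unique outflow
solution of \eqref{crs}.
\end{cor}

This covers all bounded data when the applied field is switched off or reversed,
and a uniformly filled sample when the field is lowered.

\begin{rem}
We do not treat the range $L/(\log L)^2\lesssim N\lesssim L$. We also do not prove
uniqueness of the limit when the velocity points inward on part of $\dOm$.
\end{rem}

Several tools come from earlier work. The evolution of the energy density was used
to follow vortices in \cite{Lin,JS98}, and second moments were used to annihilate
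neutral clusters in \cite{BOS1,BOS2}. Lemma \ref{lem:poh} is a variant of the
Pohozaev ball construction of \cite[Chapter 5]{SS}. Uniqueness through transport
distances goes back to Loeper \cite{Lo}; see \cite{AS,Ma} for \eqref{crs}. The new
points are a choice of scales under which all clusters at the boundary are
annihilated together, whatever their size, the boundary inequality in \eqref{weak},
and a transport cost adapted to that inequality.

\section{Conservation laws and estimates at a fixed time}

{\bf Conservation laws}. Differentiating $e$ and $j+A$ along \eqref{gl} gives, for
Lipschitz $\chi$ and $\varphi$ with $\varphi=0$ on $\dOm$,
\begin{align}
\frac d{ds}\int\chi e+\int\chi D&=\cF(\chi):=-\int\nabla\chi\cdot\langle f,\nabla_Au\rangle
+\int(h-h_{ex})\,\cE\cdot\nabla^\perp\chi,\label{energy}\\
\frac d{ds}\int\varphi\mu&=-\int\big(2\langle if,\nabla_Au\rangle-\rho\cE\big)
\cdot\nabla^\perp\varphi .\nonumber
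\end{align}
In particular $E(\Om,s)+\int_0^sF^2\le C_0NL\le L^2$. Hence
$\|j\|_2+\|h\|_2\le CL$ and $\|\nabla h\|_2\le C(L+F)$. For every set $J$ of times,
the Cauchy-Schwarz inequality gives
\begin{equation}\label{slow}
\int_J|\cF(\chi)|\le CL^2|J|^{1/2}\|\nabla\chi\|_\infty,\qquad
\int_J\Big|\frac d{ds}\int\varphi\mu\Big|\le CL^2|J|^{1/2}\|\nabla\varphi\|_\infty .
\end{equation}
The stress tensor
$S_{kl}=\langle(\nabla_Au)_k,(\nabla_Au)_l\rangle-(\frac12|\nabla_Au|^2+W)\delta_{kl}$
satisfies
\[
\operatorname{tr}S=-2W,\qquad \dv S=\langle f,\nabla_Au\rangle-hj^\perp,\qquad
S(\nu,\tau)=0\ \text{ on }\dOm.
\]
Thus, for smooth $\chi$,
\begin{equation}\label{flux}
\cF(\chi)=\int\nabla^2\chi:S+\int_\dOm\partial_\nu\chi\Big(\frac12|\nabla_Au|^2+W\Big)
-\int hj^\perp\cdot\nabla\chi+\int(h-h_{ex})\,\cE\cdot\nabla^\perp\chi .
\end{equation}

\noindent{\bf Pointwise bounds}. For $s\ge\eps^2$ we have
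\begin{equation}\label{point}
|\nabla_Au|\le\frac C\eps,\qquad |\hat\mu|\le CW\,\mathbf 1_Z,\qquad |q|^2\le CW,\qquad
\int_{B(x,\eps)}W\ge c\quad\text{for }x\in Z .
\end{equation}
To see this, choose the Coulomb gauge at time $s-\eps^2$, and $\Phi=\dv A$,
$A\cdot\nu=0$ afterwards. Then $\partial_sA-\Delta A=j$, with initial value $O(L)$ in
$H^1$ and source $O(L)$ in $L^2$. So $|A|\le CL\eps^{-1/2}\le\eps^{-1}$ on
$[s-\eps^2/2,s]$. Parabolic estimates at scale $\eps$ for the Neumann problem
$\partial_su-\Delta u=-2iA\cdot\nabla u-|A|^2u+\eps^{-2}\rho u$ give the first bound.
Those for the Dirichlet problem $\partial_sh-\Delta h=\curl j$ give $|h|\le CL/\eps$.
The other bounds follow, since $|\curl j|\le|\nabla_Au|^2+|h|$.

\medskip
\noindent{\bf Green functions}. We use the classical estimates
\begin{equation}\label{green}
|\nabla_xG|\le C\frac{\min(|x-y|,d(y))}{|x-y|^2},\qquad
|\nabla_x\nabla_yG|+|\nabla_x\nabla_y\Gamma|\le\frac C{|x-y|^2},\qquad
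|\nabla_x(G-\Gamma)|\le C.
\end{equation}
For vector fields $v$ and $X$, let $\cS(v)=v\otimes v-\frac12|v|^2I$ and
$K_X=-\frac12\big(X(x)\cdot\nabla_xG+X(y)\cdot\nabla_yG\big)$. Let
$Pg=-\partial_\nu Gg$ be the balayage of $g$ onto $\dOm$. It extends to measures on
$\overline\Om$ by the rule $\int_\dOm\varphi\,Pg=\int\varphi\,dg$ for harmonic
$\varphi$. For bounded $g$, an integration by parts gives
\begin{equation}\label{delort}
\iint K_X\,g(x)g(y)=\int\nabla X:\cS(\nabla^\perp Gg)+\frac12\int_\dOm X\cdot\nu\,(Pg)^2 .
\end{equation}
The kernel $K_X$ is conformally invariant. In the unit disk $\DD$, with
$p=1-|x|^2$, it equals
\begin{equation}\label{disc}
\frac1{8\pi}\,\frac{p(x)p(y)}{|x-y|^2+p(x)p(y)}
\Big[2\,\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}
-\frac{X\cdot\nabla p}{p}(x)-\frac{X\cdot\nabla p}{p}(y)\Big].
\end{equation}
In particular $|K_X|\le C\|X\|_{C^1}$ if $X$ is tangent to $\dOm$.

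We also need the Jacobian estimate, in the following form. It follows from
\cite[Theorems 4.1 and 6.1]{SS}, with balls of total radius $\eps^\kappa$; see also
\cite{JS02}.

\begin{pro}\label{pro:jac}
Fix $\kappa\in(0,\frac1{10}]$. Let $E\le L^2$ and $|h_{ex}|\le L$. If $U\subset\Om$ is
open and $\varphi:\R^2\to[-1,1]$ is Lipschitz and vanishes outside $U$, then for
small $\eps$
\[
\Big|\int\varphi\mu\Big|\le\frac{2(E(U)+1)}{(1-2\kappa)L}
+C\eps^\kappa L^2\|\nabla\varphi\|_\infty .
\]
\end{pro}

We call a time $s$ {\bf good} if $s\ge\eps^2$ and $F(s)\le\eps^{-1/8}$. The good times
form a closed set whose complement has measure at most $2L^2\eps^{1/4}$.

For $x$ near $a\in\dOm$, let $\theta_a(x)$ be $d(x)^2$ plus the square of the arc
length from $a$ to the projection of $x$ on $\dOm$. Then $\partial_\nu\theta_a=0$,
$\nabla\theta_a(a)=0$ and $\nabla^2\theta_a=2I+O(|x-a|)$, uniformly in $a$.

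\begin{lem}\label{lem:poh}
At a good time, every Lipschitz $\chi\ge0$ satisfies
\[
\int\chi W\le\frac CL\int\chi e+\eps^{1/9}\|\chi\|_{C^{0,1}} .
\]
In particular $\int W\le CN$, and there is $c_0>0$ such that
\begin{equation}\label{core}
E(B(x,\eps^{1/10}))\ge2c_0L\qquad\text{for }x\in Z.
\end{equation}
\end{lem}

\begin{proof}
Let $g=|\dv S|+e$, so that $\int g\le CL\eps^{-1/8}$. Consider a small ball
$B=B(a,r)$ that is contained in $\Om$ or centred on $\dOm$. Testing $\dv S$ on $B$
with $x-a$ or with $\frac12\nabla\theta_a$, respectively, gives
\begin{equation}\label{poh}
\int_BW\le Cr\int_{\partial B\cap\Om}e+Cr\int_Bg .
\end{equation}
Set $M(x)=\sup_{r>0}r^{-1}\int_{B(x,r)}W$. Fix
$\Lambda\in[\eps^{-1/4},\eps^{-1/2}]$ and let
$U_\Lambda=\{\Lambda/9\le M\le180\Lambda\}$. If $M(x)>\Lambda$, let $r$ be the largest
radius with $\int_{B(x,r)}W=\Lambda r$. Then $r\le L^2\eps^{1/4}$, and $M\ge\Lambda/9$
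on $B(x,8r)$.

Suppose that $y\in B(x,8r)$ and $\int_{B(y,r')}W>180\Lambda r'$. The maximality of $r$
forces $r'\le r$. Since $\int_{B(x,9r)}W\le9\Lambda r$, Vitali's lemma covers all such
$y$ by balls of total diameter at most $r/2$. If $d(x)\ge2r$, apply \eqref{poh} with
centre $x$ and radii in $(r,2r)$. Otherwise, centre it at the projection of $x$ and
take radii in $(3r,4r)$. At least half of these circles avoid the covering balls.
Averaging over them gives
\[
\frac1{40}\int_{B(x,40r)}W\le\Lambda r
\le C\int_{B(x,8r)\cap U_\Lambda}e+Cr\int_{B(x,8r)}g .
\]
Choose disjoint balls $B(x,8r)$ such that the balls $B(x,40r)$ cover $\{M>\Lambda\}$.
Multiplying by $\chi(x)$ and summing, we get
\[
\int_{\{M>\eps^{-1/2}\}}\chi W\le C\int_{U_\Lambda}\chi e+CL^3\eps^{1/8}\|\chi\|_{C^{0,1}} .
\]
There are at least $cL$ dyadic values of $\Lambda$, and their sets $U_\Lambda$ have
bounded overlap. Averaging over them produces the factor $C/L$.

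By the gradient bound, $\rho(x)\ge\eps^{1/8}$ implies
$M(x)\ge c\eps^{-5/8}>\eps^{-1/2}$. For the remaining points, we test
\begin{equation}\label{rho}
\tfrac12\Delta\rho=\eps^{-2}|u|^2\rho-|\nabla_Au|^2-\langle u,f\rangle,\qquad
\partial_\nu\rho=0,
\end{equation}
with $\min(\rho,\eps^{1/8})$. This gives
$\int_{\{\rho<\eps^{1/8}\}}W\le C\eps^{1/8}L^2+C\|\rho\|_2F\le C\eps^{1/8}L^2$.
Finally, \eqref{core} follows from \eqref{point} by taking for $\chi$ a cutoff
function of $B(x,\eps^{1/10})$.
\end{proof}

Let $\Pi$ be the orthogonal projection of $L^2(\Om;\R^2)$ onto gradients. It is
bounded on $L^r$ for $1<r<\infty$. As $\Om$ is simply connected,
$v=-\nabla^\perp G\curl v+\Pi v$ for every $v$. Therefore
\begin{equation}\label{hodge}
\hj=w+b+\Pi q,\qquad w=-\nabla^\perp G\hat\mu,\qquad b=\nabla^\perp Gh+\Pi j .
\end{equation}
Since $\dv j=\langle iu,f\rangle$ and $j\cdot\nu=0$, elliptic regularity gives
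\begin{equation}\label{b}
\|b\|_2\le CL,\qquad \|b\|_{H^1}\le C(L+F),\qquad \|\Pi j\|_6\le C\|f\|_{3/2}.
\end{equation}

\begin{lem}\label{lem:loc}
Let $U\subset\Om$ and let $U'$ be its $2\sqrt\eps$-neighbourhood in $\Om$. At a good
time,
\begin{align}
\int_\Om|S-\cS(\hj)|&\le C\int_\Om(W+\rho|\hj|^2)+\eps^{1/3},\label{loc1}\\
\int_U(|\nabla_Au|^2+W)&\le C\int_{U'}(W+|w|^2+|b|^2)+\eps^{1/3}.\label{loc2}
\end{align}
\end{lem}

\begin{proof}
Let $U_1$ be the $\sqrt\eps$-neighbourhood of $U$, and let $\zeta$ be a cutoff function
between $U$ and $U_1$. Testing \eqref{rho} with $\zeta^2\rho$ gives
\[
\frac12\int\zeta^2|\nabla\rho|^2\le\int\zeta^2\rho|\nabla_Au|^2+C\sqrt\eps L^2 .
\]
Where $\rho>\frac12$, we have $|\nabla_Au|^2\le CW$. Where $\rho\le\frac12$, we have
\[
\langle(\nabla_Au)_k,(\nabla_Au)_l\rangle=\partial_k|u|\,\partial_l|u|+|u|^2\hj_k\hj_l,
\qquad \tfrac12|\nabla\rho|^2-\rho|\nabla|u||^2\ge\tfrac12|\nabla|u||^2 .
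\]
Hence $\int_U|\nabla|u||^2\le C\int_{U_1}(W+\rho|\hj|^2)+C\sqrt\eps L^2$. For $U=\Om$
this yields \eqref{loc1}.

By \eqref{green}, the kernel of $\Pi$ is $O(|x-y|^{-2})$. Splitting $q$ into its parts
inside and outside $U'$, we obtain
\[
\|\Pi q\|_{L^2(U_1)}\le\|q\|_{L^2(U')}+C\eps^{-1/2}\|q\|_1 .
\]
Now \eqref{loc2} follows from \eqref{stab}, \eqref{point} and \eqref{hodge}.
\end{proof}

\section{Annihilation at the boundary. Proof of Theorem \ref{thm:exit}}

In this section constants may depend on $\delta$. Set $r_0=\eps^{2\delta}$ and
\[
\cN(s)=\frac1{2\pi}\int\varphi_{r_0/2}\,\mu(s).
\]
We call a good time {\bf clear} if $Z\cap\{d\le r_0/2\}=\emptyset$. By \eqref{stab} and
\eqref{gj},
\begin{equation}\label{deg}
\cN=\deg(u,\dOm)+O(\sqrt\eps)\qquad\text{at clear times.}
\end{equation}

\begin{pro}\label{pro:step}
If $s_0$ is good but not clear, there is a clear time
$s_1\in(s_0,s_0+\eps^{2\delta})$ such that
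$\mathcal D=\int_{s_0}^{s_1}\!\int_{\{d<\eps^\delta\}}D$ satisfies
\[
\mathcal D\ge\tfrac12c_0L,\qquad \pi L\,|\cN(s_1)-\cN(s_0)|\le(1+7\delta)\,\mathcal D .
\]
\end{pro}

\begin{proof}
We first isolate the clusters of energy at the boundary, and then show that each of
them disappears.

\step1{Choice of the scale.}
Let $r_k=r_0L^{60k}$ for $0\le k\le k_*=\lfloor\delta L/(60\log L)\rfloor$, so that
$r_k\le\eps^\delta$. For $k=0,\dots,k_*$ in turn, select a maximal family of balls
$B(a,r_k)$ with $a\in\dOm$ and $E(B(a,r_k),s_0)\ge c_0L$, keeping all the balls
selected so far pairwise disjoint. Let $\cP_k$ be the set of centres selected up to
stage $k$. Then $\#\cP_k\le CN\le L$, and $\cP_0\neq\emptyset$ by \eqref{core}.

Join two points of $\cP_k$ if their distance is at most $r_k$, and let $n_k$ be the
number of components of this graph. The integer $2\#\cP_k-n_k$ is nondecreasing in $k$
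and lies in $[0,CN]$. So for all but $CN\ll k_*$ indices, $\cP_{k+1}=\cP_k$ and the
components are unchanged. Next, a point belongs to at most two of the sets
\[
\Sigma_k=\{r_k\le\dist(\cdot,\cP_k)\le3r_{k+1}\},
\]
and the intervals $(s_0+r_k^2,s_0+r_{k+1}^2)$ are disjoint. Hence one of these
indices $k<k_*$ also satisfies
\begin{equation}\label{theta}
E(\Sigma_k,s_0)+\int_{s_0+r_k^2}^{s_0+r_{k+1}^2}F^2\,ds\le\Theta:=CN\log L .
\end{equation}
We fix this $k$ and set
\[
r=r_k,\qquad R=L^{20}r,\qquad R'=L^{40}r,\qquad \alpha=\frac{\Theta\log L}{L}.
\]
By \eqref{regime}, $\alpha\to0$.

The components have diameter at most $Lr$ and are more than $r_{k+1}$ apart. Let
$\mathcal A$ contain one point of each. At time $s_0$,
\begin{align}
&E(B(a,2Lr))\ge c_0L,\quad E(B(a,20R')\setminus B(a,2Lr))\le\Theta
&&\text{for }a\in\mathcal A,\label{cluster}\\
&E(B(a',4R'))<c_0L&&\text{for }a'\in\dOm,\ \dist(a',\mathcal A)\ge10R'.\label{else}
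\end{align}
Indeed, the annulus in \eqref{cluster} lies in $\Sigma_k$. So does the ball in
\eqref{else} if $\dist(a',\cP_k)\le2r_{k+1}$. Otherwise \eqref{else} follows from the
maximality at stage $k+1$.

\step2{A differential inequality for the second moment.}
Fix $a\in\mathcal A$. Let $\zeta$ be a cutoff function between $B(a,15R')$ and
$B(a,20R')$. Let $\vartheta$ be smooth and nonincreasing, with $\vartheta(z)=1-z$ on
$[0,\frac12]$ and $\vartheta=0$ on $[1,\infty)$. Set
\[
\beta=\vartheta(\theta_a/R^2),\qquad \chi=\zeta-\beta\ge0,\qquad
Y(s)=\frac1L\int\chi e+L^{-10}.
\]
On $B(a,15R')$, $\chi$ is comparable to $\min(1,|x-a|^2/R^2)$.

Consider a good time at which $Y\le c_1$, a small constant, and let
$n=\int_{B(a,R/4)}W$. We claim that
\begin{equation}\label{virial}
-R^2\cF(\beta)\le-n+CY+CR^2F^2\log L .
\end{equation}
Lemma \ref{lem:poh} gives $\int\chi W\le CY$. By \eqref{point}, if $c_1$ is small, $Z$
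does not meet $\{R/5\le|x-a|\le10R'\}$. Let $U'=\{R/2\le|x-a|\le2R\}$. For $x\in U'$,
\eqref{point} and \eqref{green} give
\[
|w(x)|\le\frac C{R^2}\int_{B(a,R/4)}d\,W+\frac{CL^2}{R'}
\le\frac CR\sqrt{nY}+\frac{CL^2}{R'} .
\]
The factor $d$ expresses that each vortex is screened by its mirror image.

To estimate $b$, extend it to the plane and split its Fourier transform at the
frequencies $(L^{10}R)^{-1}$ and $R^{-1}$. The low part is bounded by
$C\|b\|_2/(L^{10}R)$, and the middle part by $C\sqrt{\log L}\,\|b\|_{H^1}$. The high
part has $L^2$ norm at most $CR\|b\|_{H^1}$. By \eqref{b},
\begin{equation}\label{bloc}
\int_{B(a,2R)}|b|^2\le CR^2F^2\log L+L^{-10}.
\end{equation}

We now use \eqref{flux}. There is no boundary term, because $\partial_\nu\beta=0$. On
$\{\theta_a\le R^2/2\}$,
\[
-R^2\nabla^2\beta:S=-4W+O(Re).
\]
By \eqref{loc2}, the rest of the support of $\beta$ contributes at most
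$C(Y+nY+R^2F^2\log L)$ to $-R^2\int\nabla^2\beta:S$. Since $h=h_{ex}$ on $\dOm$,
Poincar\'e's inequality gives
\begin{equation}\label{hloc}
\|h-h_{ex}\|_{L^2(B(a,2R))}\le CR(L+F).
\end{equation}
So the two magnetic terms, multiplied by $R^2$, are at most $CRL^2+CR^2F^2$. For
small $c_1$ the term $CnY$ is absorbed, and \eqref{virial} follows.

\step3{Annihilation of each cluster.}
By \eqref{cluster} and \eqref{slow}, $Y(s_0+r^2)\le2\Theta/L$. Let
$J=[s_0+r^2,s_0+R^2L]$. By \eqref{energy}, $LY'\le\cF(\zeta)-\cF(\beta)$. By
\eqref{slow}, the integral of $|\cF(\zeta)|$ over $[s_0,s_0+2R^2L]$ is $O(L^{-10})$,
and so is the integral of $|\cF(\beta)|$ over the times that are not good. Hence
\eqref{theta} and \eqref{virial} give, for $s\in J$ and as long as $Y\le c_1$,
\[
Y(s)+\frac1{R^2L}\int_{s_0+r^2}^sn\,\mathbf 1_{\rm good}
\le C\alpha+\frac C{R^2L}\int_{s_0+r^2}^sY .
\]
Gronwall's lemma shows that the left side is at most $C\alpha\ll c_1$ on all of $J$.

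Good times fill at least half of $J$. Using \eqref{theta} again, we find a good time
$s_*\in J$ at which
\[
n+R^2F^2\log L\le C\alpha .
\]
By \eqref{point}, $Z$ does not meet $B(a,10R')$ at time $s_*$, so $|w|\le CL^2/R'$ on
$B(a,2R)$. Then \eqref{loc2}, \eqref{bloc} and \eqref{hloc} give
$\int\beta e\le C\alpha$. Therefore $\int\zeta e\le C\alpha L$ at time $s_*$. By
\eqref{energy} this bound persists up to time $s_0+2R^2L$.

\step4{Counting the vortices that were lost.}
Choose a good time $s_1\in[s_0+R^2L,s_0+2R^2L]$, and let
$U=\bigcup_{a\in\mathcal A}B(a,15R')$. The balls $B(a,20R')$ are disjoint and lie in
$\{d<\eps^\delta\}$. By Step 3, \eqref{energy} and \eqref{cluster},
\begin{equation}\label{lost}
\mathcal D\ge(1-C\alpha)E(U,s_0)\ge\tfrac12c_0L .
\end{equation}
At time $s_1$, the set $Z$ does not meet $\{d\le R'\}$. Near $\mathcal A$ this follows
from \eqref{core} and Step 3. Elsewhere it follows from \eqref{core}, because
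\eqref{else} and \eqref{slow} give $E(B(a',2R'),s_1)<2c_0L$. In particular $s_1$ is
clear. By \eqref{stab} and \eqref{slow},
\[
2\pi\cN(s_1)=\int\varphi_{R'}\,\mu(s_1)+o(1)=\int\varphi_{R'}\,\mu(s_0)+o(1).
\]
At time $s_0$, \eqref{core} and \eqref{else} show that
$Z\cap\{d\le R'\}\subset\bigcup_aB(a,11R')$. Let $\tilde\zeta$ be a cutoff function
between this union and $U$. By \eqref{stab} again,
\[
2\pi\big(\cN(s_0)-\cN(s_1)\big)
=\int\tilde\zeta\,(\varphi_{r_0/2}-\varphi_{R'})\,\mu(s_0)+o(1).
\]
Proposition \ref{pro:jac} with $\kappa=3\delta$ bounds the absolute value of the right
side by $2E(U,s_0)/((1-6\delta)L)+o(1)$. Together with \eqref{lost}, this proves the
proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exit}]
The good times that are not clear form a closed set. Apply Proposition \ref{pro:step}
at the first of them, then at the first one after the resulting $s_1$, and so on.
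Each step dissipates at least $c_0L/2$, so there are at most $CN$ steps. Let $\cT$ be
the union of the intervals $[s_0,s_1)$ and of the times that are not good. Then
$|\cT|\le\eps^\delta$, and every time outside $\cT$ is clear. This proves i).

On an interval between two steps (or before the first, or after the last), every
interior good time is clear. The other times have total measure at most
$2L^2\eps^{1/4}$. By \eqref{deg}, \eqref{slow} and continuity, $\cN$ oscillates by at
most $\eps^{1/12}$ on such an interval. Summing, we obtain
\begin{equation}\label{exit}
\pi L\,|\cN(s')-\cN(s)|\le(1+7\delta)\int_s^{s'}\!\!\int_{\{d<\eps^\delta\}}D+o(1)
\end{equation}
whenever $s<s'\notin\cT$ and either $s=0$ or $s\notin\cT$. Since degrees are integers,
\eqref{deg} gives ii).
\end{proof}

\section{The mean-field limit. Proof of Theorem \ref{thm:limit}}

Let $\delta=\delta(\eps)\to0$ so slowly that $\eps^\delta\le L^{-20}$ and that Theorem
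\ref{thm:exit}, \eqref{exit} and Proposition \ref{pro:jac} with $\kappa=3\delta$ remain
valid. We use the time $t=2Ns/L$, and call $t$ exceptional if $s\in\cT$. Set
\[
e^\eps_t=\frac{2e}{NL}\,dx,\qquad \sigma^\eps=\frac D{N^2}\,dx\,dt,\qquad
m_t^\eps=e^\eps_t+\sigma^\eps([0,t]\times\cdot),\qquad
\omega^\eps_t=\frac{\hat\mu}N,\qquad \hh^\eps=\hh[\omega_t^\eps],
\]
except that $\omega^\eps_t=0$ at exceptional times. By \eqref{energy},
$\frac d{dt}\int\chi\,dm_t^\eps=N^{-2}\cF(\chi)$. By \eqref{point} and Lemma
\ref{lem:poh},
\begin{equation}\label{dom}
\int\chi|\omega^\eps_t|\le C\int\chi\,de^\eps_t+o(1)\|\chi\|_{C^{0,1}}
\qquad\text{for }\chi\ge0 .
\end{equation}
We work on a bounded interval $[0,T]$, and pass to subsequences without relabelling.

\step1{No antivortices and no dissipation in the interior.}
By Proposition \ref{pro:jac}, every weak limit of $e_0^\eps$ dominates $\omega^0$. The
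masses agree, so $e^\eps_0\wto\omega^0$ on $\overline\Om$. Apply the same proposition
to $\varphi_{r_0/2}-\varphi$, where $\varphi\in C_c^\infty(\Om;[0,1])$ equals $1$ on a
large compact set. We obtain $2\pi\cN(0)/N\to\omega^0(\Om)$.

At a nonexceptional time, $\omega^\eps_t(\Om)=2\pi\cN/N+o(1)$. The mass of $m_t^\eps$ is
constant, so \eqref{exit} gives
\begin{equation}\label{excess}
e^\eps_t(\Om)-\omega^\eps_t(\Om)+\sigma^\eps\big([0,t]\times\{d\ge\eps^\delta\}\big)\le o(1).
\end{equation}
Take any sequence of nonexceptional times, and let $e'$ and $\omega'$ be weak limits
of $e_t^\eps$ and $\omega_t^\eps$ on $\overline\Om$. We have
$\hat\mu=\varphi_{r_0/2}\,\hat\mu$. So \eqref{stab} and Proposition \ref{pro:jac},
applied to $\varphi\,\varphi_{r_0/2}$ for Lipschitz $\varphi$, give $|\omega'|\le e'$ on
$\overline\Om$. By \eqref{excess} we conclude that
\begin{equation}\label{equi}
e_t^\eps-\omega_t^\eps\wto0\ \text{ along nonexceptional times},\qquad
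\sigma^\eps\big([0,T]\times\{d\ge\eps^\delta\}\big)\to0 .
\end{equation}
Thus $\sigma^\eps\wto\sigma$, a measure carried by $[0,\infty)\times\dOm$. H\"older's
inequality in the layer $\{d<\eps^\delta\}$ also shows that
\[
\gamma(t):=\frac{\|f\|_{3/2}+\|\cE\|_{3/2}+|h_{ex}-N\lambda|+\sqrt N}{N}
\ \longrightarrow\ 0\qquad\text{in }L^2(0,T).
\]

\step2{The stress tensor.}
Let $t$ be nonexceptional. Then $\|\omega_t^\eps\|_1\le C$, so $\nabla\hh^\eps$ is
bounded in the weak space $L^{2,\infty}$. Also $\|q\|_2^2\le CN$. The curl of the second
equation in \eqref{gl} is $-\Delta h+h=\hat\mu+\curl(\cE-q)$. Hence
\begin{equation}\label{field}
\|h-N\hh^\eps\|_{W^{1,3/2}}\le CN\gamma .
\end{equation}
By \eqref{hodge} and \eqref{b},
\begin{equation}\label{current}
\hj=-N\nabla^\perp\hh^\eps+b'+\Pi q,\qquad \|b'\|_6+\|\Pi q\|_2\le CN\gamma .
\end{equation}
By interpolation,
$\|\hj\|_4^2\le C\|\hj\|_\infty\|\hj\|_{2,\infty}\le CN(1+\gamma)/\eps$. Since
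$\|\rho\|_2\le C\eps\sqrt N$ and $\|\Pi q\|_{4/3}\le C\|\rho\|_2\|\hj\|_4$, we get
\[
\int\rho|\hj|^2+\int|\hj|\,|\Pi q|\le CN^{3/2}(1+\gamma).
\]
With \eqref{loc1} and \eqref{current}, this yields
$\|N^{-2}S-\cS(\nabla^\perp\hh^\eps)\|_1\le C\gamma(1+\gamma)$.

Given $\chi\in C^\infty(\overline\Om)$, let $X$ be a holomorphic vector field, smooth up
to $\dOm$, with $X\cdot\nu=\partial_\nu\chi$. In the disk it has the form $zg(z)$ with
$\operatorname{Re}g$ prescribed on the circle. We take $X=0$ if $\partial_\nu\chi=0$.
Then $\nabla X:\cS(v)=0$ for all $v$, and $K_{\nabla\chi-X}$ is bounded. Writing
$\hh=\hh[\omega]$ and $\tilde\omega=\omega-\hh\,dx$, define
\[
\mathcal B(\omega;\chi)=\iint K_{\nabla\chi-X}\,d\tilde\omega\,d\tilde\omega
-\int\hh\,\nabla\hh\cdot\nabla\chi .
\]
Since $\hh=\lambda+G\tilde\omega$ and $\Gamma=G-G\Gamma$, expanding the products gives
\begin{equation}\label{Q}
\cQ(\omega;\chi)=\iint K_{\nabla\chi}\,d\omega\,d\omega+\int\nabla G\hh\cdot\nabla\chi\,d\omega
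=\mathcal B(\omega;\chi)+\iint K_X\,d\tilde\omega\,d\tilde\omega .
\end{equation}
We insert our estimates in \eqref{flux}, using \eqref{delort}, \eqref{field} and
$j^\perp=\nabla h-\cE^\perp$. The result is
\begin{equation}\label{approx}
\frac d{dt}\int\chi\,dm^\eps_t=\mathcal B(\omega^\eps_t;\chi)
+\int_\dOm\partial_\nu\chi\;g^\eps+O\big(\|\chi\|_{C^2}\,\varrho^\eps(t)\big),\qquad
\varrho^\eps\to0\text{ in }L^1(0,T).
\end{equation}
Here $g^\eps=N^{-2}(\frac12|\nabla_Au|^2+W)$ at nonexceptional times. At exceptional
times we set $g^\eps=0$, and the whole flux enters the error term by \eqref{slow}.

\step3{Compactness.}
The quantity $\mathcal B(\omega^\eps_t;\chi)$ is uniformly bounded, and smooth functions
with $\partial_\nu\chi=0$ are dense in $C(\overline\Om)$. By \eqref{approx},
$m_t^\eps\wto m_t$ uniformly in $t$, where $m_t$ is weakly continuous and
$m_0=\omega^0$. Define $\omega_t=m_t-\sigma([0,t]\times\cdot)$. Then
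$e_t^\eps\wto\omega_t$ for all but countably many $t$, so $\omega_t\ge0$ for every $t$ by
right continuity.

Along a subsequence, almost every $t$ is eventually nonexceptional. For such $t$,
\eqref{equi} and \eqref{dom} give
\begin{equation}\label{conv}
\omega^\eps_t\wto\omega_t\ \text{ on }\overline\Om,\qquad
\text{and every weak limit of }|\omega^\eps_t|\text{ is at most }C\omega_t .
\end{equation}
In particular $\hh^\eps\to\hh[\omega_t]$ in $W^{1,3/2}$. With \eqref{field} this gives
the convergence of $h/N$; the exceptional times are negligible because
$\|\nabla h\|_{3/2}\le CL+N\gamma$. Every time $s$ lies within $2\eps^\delta$ of a time
outside $\cT$. So \eqref{slow}, \eqref{stab} and \eqref{equi} give $\mu/N\to\omega_t$ in
$\mathcal D'(\Om)$ for every $t$. It remains to exclude atoms and to prove \eqref{weak}.

\step4{The boundary part of the global Jacobian.}
Taking $\partial_\nu\chi=-1$ in \eqref{approx} shows that
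$\int_0^T\!\int_\dOm g^\eps\le C$. Hence the boundary currents $j\cdot\tau/N$ and
$\hj\cdot\tau/N$, set to zero at exceptional times, are bounded in
$L^2((0,T)\times\dOm)$. They have the same weak limit $\xi$, since $|q|\le\rho|\hj|$ and
$\rho^2\le4\eps^2N^2g^\eps$.

Take a smooth harmonic $\varphi$ in \eqref{gj}. As
$\int\nabla\hh^\eps\cdot\nabla\varphi=0$, \eqref{current} and \eqref{conv} give
\begin{equation}\label{trace}
P\tilde\omega_t=\xi(t)\in L^2(\dOm)\qquad\text{for a.e.\ }t.
\end{equation}
The function $P\hh$ is bounded. So the nonnegative measures $P(\omega_t|_\Om)$ and
$\omega_t|_\dOm$ both have densities in $L^2(\dOm)$. In particular $\omega_t$ has no
atoms on $\dOm$.

\step5{No atoms in the interior.}
Fix $\varphi\in C_c^\infty(\Om)$. With $\vartheta$ as in Section 3, let
\[
\Psi_R(x,y)=R^2\,\vartheta(|x-y|^2/R^2)\,\varphi(x)\varphi(y),\qquad
\chi_{t,R}=\int\Psi_R(\cdot,y)\,d\omega_t(y).
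\]
We differentiate $\iint\Psi_R\,dm_t^\eps\,dm_t^\eps$, which is $O(R^2)$, using
\eqref{approx} and \eqref{Q}. Since $\int\Psi_R(\cdot,y)\,dm^\eps_t(y)\to\chi_{t,R}$ in
$C^2$, Fatou's lemma gives
\begin{equation}\label{atoms}
-CR^2\le\int_0^T\limsup_{\eps\to0}\cQ(\omega^\eps_t;\chi_{t,R})\,dt .
\end{equation}
Write $\chi=\chi_{t,R}$. We have $|\nabla\chi|\le CR$ and $|\nabla^2\chi|\le C$, so the
integrand is bounded uniformly in $R$. For fixed $x\in\Om$, as $y\to x$,
\[
K_{\nabla\chi}(x,y)=\frac{\Delta\chi(x)}{8\pi}
+O\Big(\big|\nabla^2\chi-\tfrac12\Delta\chi\,I\big|(x)+R\Big)+o(1),
\]
locally uniformly in $x$. By \eqref{conv}, the integrand in \eqref{atoms} is at most
\[
\iint_{x\ne y}K_{\nabla\chi}\,d\omega_t\,d\omega_t+\sum_{x\in\Om}\omega_t(\{x\})^2
\Big(\frac{\Delta\chi}{8\pi}+C\big|\nabla^2\chi-\tfrac12\Delta\chi\,I\big|\Big)(x)+CR .
\]
As $R\to0$, we have $K_{\nabla\chi}\to0$ off the diagonal and
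$\nabla^2\chi(x)\to-2\varphi(x)^2\omega_t(\{x\})I$. So this bound tends to
$-\frac1{2\pi}\sum_x\varphi(x)^2\omega_t(\{x\})^3$. By \eqref{atoms}, $\omega_t$ has no
atoms in $\Om$ for a.e.\ $t$.

\step6{Passage to the limit.}
The kernel $K_{\nabla\chi-X}$ is bounded, and it is continuous on
$\overline\Om\times\overline\Om$ off the diagonal. By \eqref{conv} and Steps 4 and 5,
$\mathcal B(\omega_t^\eps;\chi)\to\mathcal B(\omega_t;\chi)$ for a.e.\ $t$. Let
$\partial_\nu\chi\le0$. Since $g^\eps\ge\frac12|j/N|^2$ at nonexceptional times, lower
semicontinuity in \eqref{approx} and \eqref{trace} give
\[
\int\chi\,d(m_t-m_{t'})\le\int_{t'}^t\Big(\mathcal B(\omega_r;\chi)
+\frac12\int_\dOm\partial_\nu\chi\,(P\tilde\omega_r)^2\Big)dr .
\]
For $x,y\in\Om$, polarising \eqref{delort} gives
$K_X(x,y)=\frac12\int_\dOm X\cdot\nu\,P\delta_x\,P\delta_y$. For $x\in\dOm$, the
definition gives $K_X(x,y)=\frac12(X\cdot\nu)(x)\,P\delta_y(x)$ if $y\in\Om$, and
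$K_X(x,y)=0$ if $y\in\dOm\setminus\{x\}$. If $\xi_0$ is the density of
$\omega_r|_\dOm$, it follows that
\[
\iint K_X\,d\tilde\omega_r\,d\tilde\omega_r
=\frac12\int_\dOm\partial_\nu\chi\,\big((P\tilde\omega_r)^2-\xi_0^2\big)
\ge\frac12\int_\dOm\partial_\nu\chi\,(P\tilde\omega_r)^2 .
\]
With \eqref{Q}, this proves \eqref{weak}. A diagonal argument in $T$ completes the
proof. \qed

\section{Weak-strong uniqueness. Proof of Theorem \ref{thm:unique}}

We transport all measures to $\DD$ by a conformal map. The velocity becomes
$\bar V=-\varkappa\nabla\hh$, with $\varkappa>0$ smooth on $\overline\DD$. It is normal
to the circle, and we extend it by $\bar V(x)=\bar V(x/|x|)$ for $|x|>1$. For a bounded
density, the extension is log-Lipschitz and has bounded divergence. If
$\bar V\cdot\nu\ge0$, its flow maps $\{|x|\ge1\}$ into itself.

\begin{proof}[Proof of i)]
Let $M=\|\omega^0\|_\infty$, and assume first that $\omega^0$ is smooth. Given a
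continuous $g(t,x)$ with values in $[\lambda^+,M]$, let $\hh=\hh[g]$. The maximum
principle gives $\lambda\le\hh\le M$, so $-\partial_\nu\hh\ge0$. Hence backward
trajectories of $-\nabla\hh$ stay in $\Om$. Solve $\dot\omega=\omega(\hh-\omega)$ along
them, with datum $\omega^0$. The solution takes values in $[\lambda^+,M]$, depends
continuously on $g$, and is H\"older continuous uniformly in $g$. Schauder's theorem
gives a fixed point. Its velocity is $C^1$ in space with divergence $\omega-\hh$, so it
is an outflow solution by Liouville's formula.

For general $\omega^0$, approximate it in $L^1$ by smooth data with the same bounds.
The velocities are equicontinuous and uniformly log-Lipschitz in space. So they and
their flows converge uniformly along a subsequence, and the limit is an outflow
solution.
\end{proof}

\begin{proof}[Proof of ii)]
By \eqref{weak} the mass of $m_t$ is constant. If it is zero there is nothing to
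prove. Otherwise we rescale $\omega$, $\lambda$ and $t$ so that it equals $1$.

\step1{Continuation outside the disk.}
Let $\bar m_t$ be the image of $\omega^0$ under the extended flow. It has bounded
density on $[0,T]$ and equals $\bar\omega_t$ in $\DD$. We let the same flow carry the
mass absorbed by $\sigma$, from its time and place of exit. Adding this mass to
$\omega_t$ gives a weakly continuous probability measure $\tilde m_t$. Both measures
live in a fixed closed ball $B$.

Let $\phi$ be continuous on $B$, smooth on $\overline\DD$ and on $B\setminus\DD$, with
$\partial_\nu\phi\le0$ from the inside. By \eqref{weak},
\begin{equation}\label{ext}
\int\phi\,d(\tilde m_t-\tilde m_{t'})\le\int_{t'}^t\Big(\cQ(\omega_r;\phi)
+\int\nabla\phi\cdot\bar V\,d(\tilde m_r-\omega_r)\Big)dr .
\end{equation}
On the circle, derivatives are taken from the inside when integrated against
$\omega_r$, and from the outside when integrated against $\tilde m_r-\omega_r$.

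\step2{The transport cost.}
Fix a small $\eta>0$. With $z=x-x'$, $\langle z\rangle=\sqrt{|z|^2+\eta}$ and
$p=(1-|x|^2)_+$, define
\[
c(x,x')=\langle z\rangle^2+\frac{p\,\langle z\rangle^2}{p+\langle z\rangle}.
\]
As a function of $(z,p)$, it has second derivatives bounded uniformly in $\eta$, and
\[
|\nabla_zc|\le C\langle z\rangle,\qquad
0\le\partial_pc=\frac{\langle z\rangle^3}{(p+\langle z\rangle)^2}.
\]
On the circle, from the inside, $\partial_\nu c=2(z\cdot x-\langle z\rangle)\le0$. This
is the purpose of the second term of $c$. It follows that
$\nabla_xc\cdot\nabla p\ge-Cp$ on $\overline\DD$.

Let $\cW(t)$ be the minimum of
$\int c\,d\pi+\eta\operatorname{Ent}(\pi\,|\,\tilde m_t\otimes\bar m_t)$ over couplings
$\pi$ of $\tilde m_t$ and $\bar m_t$, where $\operatorname{Ent}$ is the relative
entropy. We use the following facts on entropic transport with a bounded cost, see
\cite{DG}. The value $\cW(t)$ is the maximum over $\phi,\psi$ of
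\begin{equation}\label{dual}
\int\phi\,d\tilde m_t+\int\psi\,d\bar m_t-\eta\iint(\Xi-1)\,d\tilde m_t\,d\bar m_t,
\qquad \Xi=e^{(\phi(x)+\psi(x')-c)/\eta}.
\end{equation}
The maximisers $\phi_t,\psi_t$ are unique up to opposite constants, and the optimal
coupling is $\pi=\Xi_t\,\tilde m_t\otimes\bar m_t$. The marginal conditions
$\int\Xi_t(x,\cdot)\,d\bar m_t=\int\Xi_t(\cdot,x')\,d\tilde m_t=1$ define $\phi_t$ and
$\psi_t$ on all of $B$.

By uniqueness and the Arzel\`a-Ascoli theorem, the normalised potentials, their
gradients and $\cW$ are continuous in $t$. Let $\pi_x=\Xi_t(x,\cdot)\bar m_t$.
Differentiating the first marginal condition gives
$\nabla\phi_t=\int\nabla_xc\,d\pi_x$ and $\nabla^2\phi_t\le\int\nabla_x^2c\,d\pi_x$. So
on $\overline\DD$ the function $\phi=\phi_t$ satisfies
\begin{equation}\label{phi}
\nabla^2\phi\le C,\qquad \nabla\phi\cdot\nabla p\ge-Cp,\qquad |\nabla\phi|\le C\ell,
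\qquad \ell(x)^2:=\cW+\int|x-x'|^2\,d\pi_x .
\end{equation}
Note that $\eta\le\cW\le C$ and $\int\ell^2\,d\tilde m\le2\cW$. Constants do not depend
on $\eta$.

\step3{Estimate of the interaction.}
Let $\Lambda(s)=s\log(e+1/s)$. We claim that, at a.e.\ time, every smooth $\phi$
satisfying \eqref{phi} obeys
\begin{equation}\label{key}
\cQ(\omega;\phi)\le\int\nabla\phi\cdot\bar V\,d\omega+C\Lambda(\cW).
\end{equation}
Let $\mathcal U=\{(x,y):|x-y|\le\ell(x)+\ell(y)\}$. If $(x,y)\in\mathcal U$ and
$\ell(y)\le\ell(x)$, Chebyshev's inequality gives $\pi_y(B(x,4\ell(x)))\ge\frac34$. (In
this section balls are taken in $\R^2$.) As $\bar m$ has bounded density,
\begin{equation}\label{near}
(\tilde m\otimes\tilde m)(\mathcal U)
\le\frac83\int\bar m(B(x,4\ell(x)))\,d\tilde m(x)\le C\cW .
\end{equation}
By \eqref{phi}, \eqref{green} and \eqref{disc} with $X=\varkappa\nabla\phi$, the kernel
of $\cQ$ is at most $C$. So the pairs in $\mathcal U$ contribute at most $C\cW$.

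Let $k(x,y)=-\varkappa(x)\nabla_x\Gamma(x,y)$, extended by zero for $|y|\ge1$. By
\eqref{green},
\[
|k(x,y)|\le\frac C{|x-y|},\qquad
|k(x,y)-k(x,y')|\le\frac{C|y-y'|}{|x-y|\,|x-y'|}.
\]
Outside $\mathcal U$ we undo the symmetrisation. It then remains to bound
\[
\iint\ell(x)\,\big|\mathbf 1_{\mathcal U^c}(x,y)\,k(x,y)-k(x,y')\big|\,d\pi(y,y')\,d\omega(x).
\]
Where $|x-y'|\le\ell(x)$, the integrand is at most $C\ell(x)/|x-y'|$, and this part
contributes at most $C\int\ell^2\,d\omega\le C\cW$. Where $|x-y'|>\ell(x)$ and
$(x,y)\in\mathcal U$, the integrand is bounded, and \eqref{near} applies. In the
remaining case it is at most
\[
C\frac{\ell(x)^2}{|x-y'|^2}+C\frac{|y-y'|^2}{|x-y|^2}.
\]
Since $|x-y'|\ge\sqrt\cW$, integrating first in $y'$ bounds the first term by
$C\Lambda(\cW)$. For the second, $|x-y|\ge\ell(x)$ implies
$\cW+\int|x'-y|^2\,d\pi_x\le4|x-y|^2$. Jensen's inequality then gives
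\[
\int_{\{x:\,|x-y|\ge\ell(x)\}}\frac{d\omega(x)}{|x-y|^2}
\le4\int\frac{d\bar m(x')}{\cW+|x'-y|^2}\le C\log(e+1/\cW).
\]
As $\int|y-y'|^2\,d\pi\le\cW$, this proves \eqref{key}.

\step4{Conclusion.}
For $t'<t$, we use $(\phi_t,\psi_t)$ in \eqref{dual} at time $t'$. By the marginal
conditions,
\[
\cW(t)-\cW(t')\le\int\phi_t\,d(\tilde m_t-\tilde m_{t'})+\int\psi_t\,d(\bar m_t-\bar m_{t'})
+\eta\iint\Xi_t\,d(\tilde m_t-\tilde m_{t'})\,d(\bar m_t-\bar m_{t'}).
\]
For fixed $\eta$, the last term is $o(t-t')$ uniformly, since $\bar m$ moves with
bounded speed and $\tilde m$ is weakly continuous. If $t-t'$ is small and
$r\in[t',t]$, then $|\nabla\phi_t-\nabla\phi_r|\le\sqrt\eta$. So $\phi_t$ satisfies
\eqref{phi} at time $r$. We apply \eqref{ext} and \eqref{key}, and sum over finer and
finer partitions:
\[
\cW(t)-\cW(0)\le\int_0^t\Big(C\Lambda(\cW)+\int\nabla_zc\cdot\big(\bar V(x)-\bar V(x')\big)d\pi
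+\iint\partial_pc\;\nabla p\cdot\bar V(x)\,d\pi_x\,d\omega_r\Big)dr .
\]
Since $\bar V$ is log-Lipschitz and points outward,
$\nabla p\cdot\bar V\le Cp\log(e/p)$ on $\overline\DD$. Both integrands are therefore at
most $C\Lambda(\langle z\rangle^2)$. As $\Lambda$ is concave and increasing,
\[
\cW(t)\le\cW(0)+C\int_0^t\Lambda(\cW)\,dr .
\]
At $t=0$ the two measures coincide. Coupling them independently within each square of
a grid of mesh $\sqrt\eta$ gives $\cW(0)\le C\eta\log(1/\eta)$. By Osgood's lemma,
$\cW(t)\to0$ as $\eta\to0$. Since $\int|z|^2\,d\pi\le\cW$, we obtain
$\tilde m_t=\bar m_t$. This measure does not charge the circle, so restricting to
$\overline\DD$ gives $\omega_t=\bar\omega_t$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} L. Ambrosio and S. Serfaty. A gradient flow approach to an evolution
problem arising in superconductivity. {\em Comm. Pure Appl. Math.}, 61, 2008.

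\bibitem{BOS1} F. Bethuel, G. Orlandi and D. Smets. Collisions and phase-vortex
interactions in dissipative Ginzburg-Landau dynamics. {\em Duke Math. J.}, 130, 2005.

\bibitem{BOS2} F. Bethuel, G. Orlandi and D. Smets. Quantization and motion law for
Ginzburg-Landau vortices. {\em Arch. Ration. Mech. Anal.}, 183, 2007.

\bibitem{CRS} S. J. Chapman, J. Rubinstein and M. Schatzman. A mean-field model of
superconducting vortices. {\em European J. Appl. Math.}, 7, 1996.

\bibitem{CHL} Z. Chen, K.-H. Hoffmann and J. Liang. On a non-stationary
Ginzburg-Landau superconductivity model. {\em Math. Methods Appl. Sci.}, 16, 1993.

\bibitem{De} J.-M. Delort. Existence de nappes de tourbillon en dimension deux.
{\em J. Amer. Math. Soc.}, 4, 1991.

\bibitem{DG} S. Di Marino and A. Gerolin. An optimal transport approach for the
Schr\"odinger bridge problem and convergence of Sinkhorn algorithm.
{\em J. Sci. Comput.}, 85, 2020.

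\bibitem{Du} Q. Du. Global existence and uniqueness of solutions of the
time-dependent Ginzburg-Landau model for superconductivity. {\em Appl. Anal.}, 53, 1994.

\bibitem{DS} M. Duerinckx and S. Serfaty. Mean-field dynamics for Ginzburg-Landau
vortices with pinning and forcing. {\em Ann. PDE}, 4, 2018.

\bibitem{E} W. E. Dynamics of vortex liquids in Ginzburg-Landau theories with
applications to superconductivity. {\em Phys. Rev. B}, 50, 1994.

\bibitem{IK} R. Ignat and M. Kurzke. Global Jacobian and $\Gamma$-convergence in a
two-dimensional Ginzburg-Landau model for boundary vortices.
{\em J. Funct. Anal.}, 280, 2021.

\bibitem{JS98} R. L. Jerrard and H. M. Soner. Dynamics of Ginzburg-Landau vortices.
{\em Arch. Rational Mech. Anal.}, 142, 1998.

\bibitem{JS02} R. L. Jerrard and H. M. Soner. The Jacobian and the Ginzburg-Landau
energy. {\em Calc. Var. Partial Differential Equations}, 14, 2002.

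\bibitem{KS} M. Kurzke and D. Spirn. Vortex liquids and the Ginzburg-Landau equation.
{\em Forum Math. Sigma}, 2, 2014.

\bibitem{Lin} F.-H. Lin. Some dynamical properties of Ginzburg-Landau vortices.
{\em Comm. Pure Appl. Math.}, 49, 1996.

\bibitem{LZ} F.-H. Lin and P. Zhang. On the hydrodynamic limit of Ginzburg-Landau
vortices. {\em Discrete Contin. Dynam. Systems}, 6, 2000.

\bibitem{Lo} G. Loeper. Uniqueness of the solution to the Vlasov-Poisson system with
bounded density. {\em J. Math. Pures Appl.}, 86, 2006.

\bibitem{Ma} E. Mainini. A global uniqueness result for an evolution problem arising
in superconductivity. {\em Boll. Unione Mat. Ital. (9)}, 2, 2009.

\bibitem{SS04} E. Sandier and S. Serfaty. Gamma-convergence of gradient flows with
applications to Ginzburg-Landau. {\em Comm. Pure Appl. Math.}, 57, 2004.

\bibitem{SS} E. Sandier and S. Serfaty. {\em Vortices in the magnetic Ginzburg-Landau
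model}. Birkh\"auser, Boston, 2007.

\bibitem{Sc} S. Schochet. The point-vortex method for periodic weak solutions of the
2-D Euler equations. {\em Comm. Pure Appl. Math.}, 49, 1996.

\bibitem{Se07} S. Serfaty. Vortex collisions and energy-dissipation rates in the
Ginzburg-Landau heat flow, Parts I and II. {\em J. Eur. Math. Soc.}, 9, 2007.

\bibitem{Se17} S. Serfaty. Mean field limits of the Gross-Pitaevskii and parabolic
Ginzburg-Landau equations. {\em J. Amer. Math. Soc.}, 30, 2017. arXiv:1507.03821.

\bibitem{Sp} D. Spirn. Vortex dynamics of the full time-dependent Ginzburg-Landau
equations. {\em Comm. Pure Appl. Math.}, 55, 2002.

\end{thebibliography}
\end{document}
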